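\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}

\def\Real{\mathbb{R}}
\def\e{\varepsilon}
\def\dg{^\circ}
\def\ip#1{\langle #1\rangle}
\def\Ungor{\"Ung\"or}
\def\Krizek{K\v{r}\'{\i}\v{z}ek}

\begin{document}

\title{Building an Acute Mesh of Four-Dimensional Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a locally finite, face-to-face triangulation of $\Real^4$ in which every dihedral angle is less than $90\dg$. This disproves a conjecture of \Krizek\ and settles the only dimension that was still open: $\Real^d$ has an acute triangulation if and only if $d\le4$. The triangulation fills the shells between an infinite sequence of nested convex polytopes. Each polytope is obtained from its predecessor by an advancing front construction in the three-sphere.
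\end{abstract}


\section{Introduction}

A simplicial mesh is \emph{acute} if all its dihedral angles are less than $90\dg$. Such meshes give finite element methods a discrete maximum principle, and they are the input required by the Tent Pitcher space-time meshing algorithm of \Ungor\ and Sheffer~\cite{US}. Because acute meshes were not known to exist beyond a few planar cases, Erickson, Guoy, Sullivan, and \Ungor~\cite{EGSU} modified that algorithm to accept arbitrary ground meshes in any dimension, at the price of additional constraints on its time steps.

The same application led Eppstein, Sullivan, and \Ungor~\cite{ESU} to the most basic existence question, in which the domain is all of space. They found acute triangulations of $\Real^3$. There are none in $\Real^d$ for $d\ge5$ \cite{Krizek,KPP}. \Krizek~\cite{Krizek} conjectured in 2006 that there are none in $\Real^4$ either, and Kopczy\'nski, Pak, and Przytycki~\cite{KPP} confirmed this for periodic triangulations and for triangulations by simplices of bounded shape.

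In this paper, we show that the conjecture is false.

Section~\ref{S:problem} fixes the terminology and reviews earlier work. Section~\ref{S:nested} reduces the problem to a refinement problem in the three-sphere. The next three sections develop the tools for solving it: nearly equilateral surface meshes in Section~\ref{S:surface}, an acute slab over any such mesh in Section~\ref{S:slab}, and an advancing front in Section~\ref{S:front}. We combine them in Section~\ref{S:main}, and we close with open problems in Section~\ref{S:outro}.


\section{Acute Triangulations}
\label{S:problem}

A \emph{triangulation} of $\Real^d$ is a locally finite geometric simplicial complex whose union is $\Real^d$. If $\lambda_0,\lambda_1,\dots$ are the barycentric coordinates on the affine hull of a simplex, we write
\[
	c_{ij}=-\ip{\nabla\lambda_i,\nabla\lambda_j}\qquad(i\ne j).
\]
The gradients are inward normals to the facets, so the simplex is acute exactly when every $c_{ij}$ is positive. Points and segments are acute. The interior of a simplex always means its relative interior, and $\sigma*\rho$ denotes the simplex spanned by the vertices of $\sigma$ and $\rho$. The unit sphere in $\Real^4$ is $S^3$.

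\subsection*{Previous Results}

Every polygon has an acute triangulation~\cite{BZ}. Eppstein \emph{et al.}~\cite{ESU} gave acute triangulations of $\Real^3$ and of an infinite slab, based on the Frank--Kasper crystal structures. Acute triangulations of the cube were found by VanderZee \emph{et al.}~\cite{VHZG} and by Kopczy\'nski \emph{et al.}~\cite{KPP}. See \cite{BKKS} for a survey.

The negative results all start from the fact that at least five acute simplices surround each face of codimension two. In five or more dimensions, this condition already fails around a single vertex \cite{Krizek,KPP}. In four dimensions a vertex can be surrounded, by coning the boundary of the regular 600-cell to its center. However, Kopczy\'nski \emph{et al.}\ showed that the number of vertices in any triangulated ball satisfying the condition is at most proportional to the size of its boundary. They deduced that an acute triangulation of $\Real^4$ cannot be periodic, and that its dihedral angles cannot be bounded away from $90\dg$. To our knowledge, these were the strongest results about $\Real^4$.

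\subsection*{New Results}

We prove that $\Real^4$ has an acute triangulation. In fact, \emph{every} way of surrounding a point by acute 4-simplices, face to face, extends to an acute triangulation of the whole space (Theorem~\ref{Th:main}). As the results above require, our simplices become more and more elongated. The proof does not rely on machine computation.

Several ingredients have precedents. The polytopes of Section~\ref{S:nested} are perfectly centered in the sense of Fukuda and Weibel~\cite{FW}. Nearly equilateral triangulations of closed surfaces go back to Colin de Verdi\`ere and Marin~\cite{CM}. We also need control of edge lengths and conformity to a graph, and for this we approximate a frame field by many small dislocations, an idea from crystal physics made precise by Kupferman and Maor~\cite{KM}. Our slab is modeled on the 600-cell and is a relative of the structures in \cite{ESU,KPP}. Our advancing front uses Edelsbrunner's duality for unions of balls~\cite{E}. It is similar in spirit to the disk packings of Bern \emph{et al.}~\cite{BMR} and to the cones over fine spherical meshes of VanderZee \emph{et al.}~\cite{VHGZR}.


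\section{Nested Polytopes}
\label{S:nested}

Most of our simplices are joins of two orthogonal simplices. For an interior point $x$ of an acute simplex $\sigma$, with barycentric coordinates $p_i$, define
\[
	\mu(\sigma,x)=\max_{i\ne j}\sqrt{p_ip_j/c_{ij}},
\]
with $\mu=0$ if $\sigma$ is a point. This quantity scales like a length.

\begin{lemma}
\label{L:join}
Let $\sigma$ and $\rho$ be simplices whose affine hulls have orthogonal directions and are joined by a common perpendicular $xy$ of length $D>0$. If both are acute, $x$ and $y$ are interior to them, and $\mu(\sigma,x),\mu(\rho,y)<D$, then $\sigma*\rho$ is acute. When $\rho$ is a point, the converse also holds.
\end{lemma}

\begin{proof}
Let $n=(y-x)/D$, and let $p_i$ and $q_j$ be the barycentric coordinates of $x$ and $y$. In the join, the barycentric gradients of $\sigma$ change by $-p_in/D$, and those of $\rho$ change by $q_jn/D$. Thus the coefficient of an edge of $\sigma$ becomes $c_{ii'}-p_ip_{i'}/D^2$, and similarly for $\rho$, while an edge from $\sigma$ to $\rho$ has coefficient $p_iq_j/D^2$.
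\end{proof}

The converse includes the well-known fact that faces of acute simplices are acute.

For a simplex $\sigma$ in $\Real^4$, let $f_\sigma$ be the point of its affine hull closest to the origin. We call $\sigma$ \emph{centered} if it is acute and $f_\sigma$ is interior to it, and we then write $\mu(\sigma)=\mu(\sigma,f_\sigma)$. We call $\sigma$ \emph{good} if $0*\sigma$ is an acute simplex. By Lemma~\ref{L:join},
\begin{equation}
	\boxed{\ \sigma\text{ is good}\iff\sigma\text{ is centered and }\mu(\sigma)<|f_\sigma|.\ }
\label{eq:good}
\end{equation}
Suppose the cones over a finite complex of good tetrahedra form a complete fan. We call the union $P$ of the simplices $0*\sigma$ an \emph{acute star}. Adjacent boundary tetrahedra meet at the sum of two acute angles, so $P$ is a convex polytope with these tetrahedra as its facets. The 600-cell of circumradius 1 is an example: its facets are regular with edge length $a=(\sqrt5-1)/2$, and $\mu^2=a^2/8<1-3a^2/8=|f|^2$.

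For a face $\sigma$ of $P$, let $N(\sigma)$ be its cone of outward normals. These cones form the \emph{normal fan} of $P$.

\begin{lemma}
\label{L:nest}
Let $P$ and $P'$ be acute stars such that the cones over the faces of $P'$ refine the normal fan of $P$. For all sufficiently large $R$, the region between $\partial P$ and $\partial(RP')$ has an acute triangulation that subdivides neither boundary.
\end{lemma}

\begin{proof}
Assume $P$ lies in the interior of $RP'$. We use the simplices $\sigma*R\rho$, where $\sigma$ is a face of $P$ and $\rho\subset N(\sigma)$ is a face of $P'$. The maximal ones have $\dim\sigma+\dim\rho=3$.

First we check that they form a triangulation. Fix a point $q$, let $\pi_t$ be the closest point to $q$ in $(1-t)P$, and let $g(t)$ be the least $r\ge0$ with $q-\pi_t\in rP'$. For $0<t<1$, we can write $q=(1-t)x+ty$, with $x\in\partial P$ and $y\in\partial(RP')$ an outward normal at $x$, if and only if $g(t)=tR$. In that case $x$ and $y$ are unique. As long as $\pi_t$ stays inside one face $(1-t)\sigma$, its derivative is $-f_\sigma$, so $g$ is Lipschitz with a constant independent of $q$. Hence $tR-g(t)$ is strictly increasing when $R$ is large. It is at most 0 at $t=0$, with equality exactly when $q\in P$, and it is at least 0 at $t=1$ exactly when $q\in RP'$. Thus our simplices and their faces stay in the closed region between the two boundaries, and each point of that region is interior to exactly one of them.

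Now consider a maximal simplex. The linear span of $\rho$ is the orthogonal complement of the direction of $\sigma$. The common perpendicular therefore starts at $f_\sigma$, ends at $Rf_\rho+O(1)$, and has length $R|f_\rho|+O(1)$. Since $\sigma$ is centered and $\mu(\rho)<|f_\rho|$, Lemma~\ref{L:join} applies for large $R$.
\end{proof}

To fill $\Real^4$, it now suffices to solve the following \emph{refinement problem}.
\begin{quote}
Given an acute star, find another whose fan refines the normal fan of the first.
\end{quote}

We will solve it with tiny tetrahedra near $S^3$, and it helps to think of their vertices as weighted points. The \emph{weight} of $v\in\Real^4$ is $w(v)=|v|^2-1$, and the \emph{power} of $x$ with respect to $v$ is
\[
	|x-v|^2-w(v)=|x|^2+1-2\ip{x,v}.
\]
Then $f_\sigma$ is the \emph{power center} of $\sigma$, the point of its affine hull that has the same power with respect to every vertex. Being centered is thus an open condition on edge lengths and weights. It is unchanged if we multiply lengths by $s$ and weights by $s^2$. A triangle inscribed in $S^3$ is centered if and only if it is acute.

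\begin{lemma}
\label{L:level}
Let $\sigma$ and $\rho$ be centered, and suppose $\ip{u,v}=c<\min\{|f_\sigma|^2,|f_\rho|^2\}$ for all $u\in\sigma$ and $v\in\rho$. Let $D^2=|f_\sigma|^2+|f_\rho|^2-2c$. If $\mu(\sigma),\mu(\rho)\le D/2$, then $\sigma*\rho$ is centered, $|f_{\sigma*\rho}|^2>c$, and
\[
	\mu(\sigma*\rho)^2\le\max\bigl\{|f_\rho|^2-c,\ \tfrac43\mu(\rho)^2\bigr\}.
\]
\end{lemma}

\begin{proof}
The two simplices have orthogonal directions and common perpendicular $f_\sigma f_\rho$, of length $D$, so the join is acute. Let $\alpha=|f_\sigma|^2-c$ and $\beta=|f_\rho|^2-c$, so that $\alpha+\beta=D^2$. Then $f_{\sigma*\rho}=(\beta f_\sigma+\alpha f_\rho)/D^2$. This point is interior and has squared length $c+\alpha\beta/D^2$. By the proof of Lemma~\ref{L:join}, the ratio $p_ip_j/c_{ij}$ at this point equals $\alpha\beta/D^2\le\beta$ for an edge from $\sigma$ to $\rho$. It is at most $\beta^2/(3D^2)\le\beta$ for an edge of $\sigma$, and at most $\frac43\mu(\rho)^2$ for an edge of $\rho$.
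\end{proof}


\section{Nearly Equilateral Surface Meshes}
\label{S:surface}

Call a triangle \emph{$\lambda$-regular} if its side lengths all lie in $[1/\lambda,1]$ or all lie in $[1,\lambda]$. Its angles then lie between $2\arcsin(1/(2\lambda))$ and $2\arcsin(\lambda/2)$. Throughout, $\kappa=\sqrt{1.45}\approx1.2042$ and $\kappa\le\lambda\le4/3$. A triangle is \emph{within $\e$} of being $\lambda$-regular if changing its side lengths by at most $\e$ makes it so.

A \emph{stretch} is an orientation-preserving linear map between Euclidean planes with singular values $1$ and $m$, for some $m\in[1/\lambda,\lambda]$. It takes unit equilateral triangles to $\lambda$-regular triangles. Our meshes look locally like a stretched triangular lattice, apart from isolated defects.

The basic defect is a \emph{dislocation} $X$. Take two half-planes of the unit triangular lattice, with boundary vertices $\ell_j$ and $r_j$ for $j\in\mathbb{Z}$. Join them by the triangles $\ell_jr_jr_{j+1}$ and $\ell_j\ell_{j+1}r_{j+1}$ for $j\ge0$, and by their mirror images under $j\mapsto-j$. Then $\ell_0$ has degree 7, $r_0$ has degree 5, and all other vertices have degree 6. Away from the edge $\ell_0r_0$, developing the equilateral triangles into $\mathbb{C}$ defines a closed complex 1-form $\omega_X$ whose integral along each edge is a sixth root of unity. Its period around $\ell_0r_0$ is also a sixth root of unity. By rotating, we can make the period any of the six.

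\begin{lemma}
\label{L:disloc}
For every $\e>0$ there is a radius $R$ with the following property. For every stretch $M$ of $\mathbb{C}$, there is a straight-line embedding of $X$ onto the plane in which every triangle is within $\e$ of being $\lambda$-regular, and every edge $e$ outside the disk of radius $R$ is within $\e$ of the vector $M\int_e\omega_X$.
\end{lemma}

\begin{proof}
For $u\in[0,1]$, place the vertices as follows. Each half-plane consists of three $60\dg$ sectors. Map these linearly to consecutive sectors at the origin, preserving length along their bounding rays. On the left, use sectors of angle $60\dg-10.8\dg u$, arranged symmetrically about the negative real axis. On the right, use sectors of angle $60\dg+10.8\dg u$, arranged symmetrically about the positive real axis. Finally, translate each vertex on the right by $e^{-i(1-u)\varphi/3}$, where $\varphi\in[-\pi/2,\pi/2]$ is its polar angle before the deformation.

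For $u=1$, this is an embedding. Every triangle is isosceles with unit legs and apex angle $49.2\dg$, $70.8\dg$, or, between the half-planes, $73.8\dg$. The bases lie in $[0.832,1.201]\subset[1/\kappa,\kappa]$. For general $u$, the triangles at distance $r$ from the origin are within $O(1/r)$ of isosceles triangles with unit legs and apex angles $60\dg\pm10.8\dg u$ or $60\dg+13.8\dg u$. Now let $u$ depend on $r$, equal to $1$ on a large disk and then decreasing to $0$ with $r|u'(r)|$ uniformly small. This changes each edge vector by $O(r|u'|)$. After a rotation, we have proved the lemma when $M$ is any rotation.

For a general stretch, it suffices to compose with a map that is the identity on a large disk and equals $(x,my)$ far away. Use $(x,y)\mapsto(x,my+\chi(x)g(y))$. Here $g$ has compact support, $g(y)=(1-m)y$ on a long interval, $g''$ is small, and $g'$ stays close to the interval between $0$ and $1-m$. The cutoff $\chi$ equals 1 on a long interval and decreases so slowly that $\chi'g$ and $\chi'$ are small. The derivative of this map varies slowly and is everywhere close to a stretch.
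\end{proof}

\begin{lemma}
\label{L:surface}
Let $\Sigma$ be a compact oriented surface divided into curvilinear polygons, with smooth Riemannian metrics on the closed polygons that agree along their edges. Suppose every corner angle is less than $180\dg$ and has the form $60\dg kt$, with $k$ an integer and $t\in[1/\lambda,\lambda]$. For every $\e>0$, there are arbitrarily small $s$ and triangulations refining the polygons in which every triangle, scaled by $1/s$, is within $\e$ of being $\lambda$-regular.
\end{lemma}

Here side lengths are distances between vertices. The proof also shows that straightening a triangle in local coordinates preserves its orientation.

\begin{proof}
We choose a frame field for the lattice, make it integrable away from finitely many punctures, and repair the punctures with dislocations.

\emph{The frame field.} In each polygon, mark the corners and some interior points. Near each mark, choose a chart onto a plane sector or disk that is an isometry at the mark and preserves length along the edges. After an arbitrarily small change of metric, these charts are isometries near the marks. In polar coordinates there, set
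\[
	\omega=e^{i\theta/t}\bigl(dr+i\,r\,d\theta/m(r)\bigr),
\]
where $t=6/5$ or $6/7$ at an interior mark, and $m(r)$ passes smoothly and monotonically from $t$ near $r=0$ to $1$ near the rim of the chart. We regard $\omega$ as defined up to multiplication by sixth roots of unity. In a smaller \emph{polar zone} around the mark, $\omega=d(re^{i\theta/t})$ is closed.

On the rest of the polygon, we extend $\omega$ smoothly as an oriented isometry from each tangent plane to $\mathbb{C}$, taking the unit tangents of the edges to sixth roots of unity. This amounts to extending a map to the circle $\Real/\frac\pi3\mathbb{Z}$, which is possible if its degrees on the boundary curves sum to zero. Each interior mark contributes $+1$ or $-1$, according to our choice of $t$, so we can arrange this. Away from the marks, $\omega^{-1}$ is now a stretch, and $d\omega$ is bounded.

\emph{Making it integrable.} Fix a smooth triangulation refining the polygons, with the marks among its vertices, and subdivide each of its triangles regularly into $n^2$ \emph{patches}. Let $s=1/n^2$, and let $\mathcal{L}$ be the lattice $s\,\mathbb{Z}[e^{i\pi/3}]$. For each patch edge $e$, choose $v_e\in\mathcal{L}$ within $O(s)$ of $\int_e\omega$. Along the edges of the polygons, do this by rounding the arclength coordinates of the patch vertices to multiples of $s$, in the same way for both incident polygons. In a polar zone, do it by rounding the values of $re^{i\theta/t}$ at the remaining patch vertices and taking differences.

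The sum of the $v_e$ around a patch is $O(s)$, by Stokes' theorem, and it vanishes in the polar zones. Write it as a sum of $O(1)$ shortest lattice vectors $b_j$, using none if it vanishes. For each $b_j$, choose a puncture in the patch, at distance $\Omega(1/n)$ from the other punctures and from the boundary, and let $\theta_j$ be the angle around it. On the patch, set
\[
	\omega'=\omega+\alpha+\sum_j b_j\frac{d\theta_j}{2\pi}+dh .
\]
Here $\alpha$ is a primitive of $-d\omega$ of size $O(1/n)$. We choose $h$ so that along each side $e$, the form $\omega'-\omega$ is the constant multiple of arclength that makes $\int_e\omega'=v_e$. The periods match, so this determines a function on the boundary of the patch with Lipschitz constant $O(1/n)$, and we extend it by coning.

The form $\omega'$ is closed, its tangential parts match across patch edges, and
\[
	\omega'-\omega=O(1/n)+O(s/\text{distance to the nearest puncture}).
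\]
At distances from the punctures that are large compared with $s$, its local primitives are therefore local homeomorphisms. Normalize them to take patch vertices into $\mathcal{L}$, and pull back the lattice triangulation. The pullbacks agree with each other, and the edges of the polygons are unions of lattice edges.

\emph{Repairing the punctures.} At each puncture, apply Lemma~\ref{L:disloc} with $M=\omega^{-1}$ and period $b_j/s$, and scale by $s$. We may assume $R\ge1/\e$. On the annulus with radii $2Rs$ and $4Rs$, both $\omega'$ and the form of the embedded dislocation are within $O(\e)$ of $M^{-1}$, and they have the same period. Their primitives thus differ by a single-valued function with Lipschitz constant $O(\e)$. After subtracting a lattice vector, this function has size $O(\e Rs)$. Interpolating with a cutoff function joins the two triangulations and keeps the derivative within $O(\e)$ of $M^{-1}$. For large $n$, the repaired disks are disjoint and lie inside their patches.

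Outside the polar zones, every triangle now comes from Lemma~\ref{L:disloc} or is within $O(\e)$ of a stretched lattice triangle. In a polar zone, a triangle is, up to relative error $O(1/n)$, the image of an equilateral triangle in a $60\dg$ sector under $(r,\theta)\mapsto(r,t\theta)$. This map between convex sectors multiplies all distances by factors between $1$ and $t$, so the image is $\lambda$-regular. The same bound prevents the image from degenerating as $t$ moves to $1$, so its orientation is correct.
\end{proof}

Every angle between $90\dg$ and $180\dg$ satisfies the hypothesis with $\lambda=4/3$: take $k=2$ up to $144\dg$ and $k=3$ beyond. We will use three cases of the lemma.
\begin{equation}
\begin{array}{c|c|c}
\text{corner angles}&\lambda&\text{resulting mesh angles}\\ \hline
(90\dg,180\dg)&4/3&(44\dg,83.7\dg)\\
{[96\dg,150\dg]}&5/4&(47\dg,78\dg)\\
{[100\dg,144\dg]}&\kappa&(49\dg,75\dg)
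\end{array}
\label{eq:table}
\end{equation}


\section{Filling a Single Slab}
\label{S:slab}

Let $B$ be a mesh of $\kappa$-regular triangles in the horizontal plane of $\Real^3$. We triangulate the slab $|z|\le1.12$ over $B$, without subdividing the triangles on its top and bottom. For a triangle of $B$, let $V$ be the mean squared distance from its centroid to its vertices, which is one ninth of the sum of its squared side lengths. We use the following weighted vertices and their mirror images in the plane $z=0$.
\[
\begin{array}{c|l|c|c}
\text{name}&\text{above each}&\text{height}&\text{weight}\\ \hline
a&\text{vertex}&1.12&0.27\\
g&\text{centroid}&0.5&V/2-0.12\\
b&\text{vertex}&0.32&0.03\\
m&\text{edge midpoint}&0&0
\end{array}
\]
Each triangle of $B$ gives tetrahedra $aa'a''g$ and $mm'm''g$. Each corner of a triangle gives $bgmm'$ and $b\bar bmm'$, where $\bar b$ is the mirror image of $b$, and $m,m'$ belong to the two sides at that corner. Above each edge is a convex pentagon $aa'b'mb$, pierced by the segment $gg'$ of the two adjacent triangles. Joining $gg'$ to its five sides gives tetrahedra of types $aa'gg'$, $abgg'$, and $bmgg'$. We include all mirror images.

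The five tetrahedra on $gg'$ wrap once around it. Every other interior triangle also lies in exactly two tetrahedra, on opposite sides of its plane. This is clear for the vertical triangles $abg$ and $b\bar bm$ and for the horizontal triangle $mm'm''$. For $aa'g$, $bgm$, $gmm'$, and $bmm'$, one of the two remaining vertices is above the plane and the other is below it.

\begin{lemma}
\label{L:slab}
Each of these tetrahedra is acute and contains its power center in its interior.
\end{lemma}

\begin{proof}
Consider a $\kappa$-regular triangle with vertices $(\pm l,0)$ and $(x,y)$, where $y>0$. The area of an acute triangle increases with each side. An altitude increases with the two adjacent sides and decreases with the base. Evaluating at the extremes gives
\begin{equation}
	0.1724\le l^2\le0.3625,\quad 0.4396\le y^2\le1.2,\quad
	1.326\le y/l\le2.191,\quad 0.2986\le ly\le0.628.
\label{eq:size}
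\end{equation}
If we scale the squared sides into $[1,1.45]$, then $d=4l|x|\le0.45$ is the difference of two of them. The area is at least that of the triangle with squared sides $1,1,1+d$, so $x^2/y^2\le d^2/((1+d)(3-d))$. Hence
\begin{equation}
	|x|\le0.45\,l,\qquad |x|\,l\le0.1125,\qquad |x|\le0.235\,y.
\label{eq:skew}
\end{equation}
With the same scaling, let $A,A',C$ be the angles, and let $p\in[1,1.45]$ be the product of the sides at $C$. Then $\cos C\ge1-0.725/p\ge0.275p$. The opposite side, of length $\ell$, has coefficient
$c_{ij}=\cos C/(p\sin^2C)=(1-\cot A\cot A')/\ell^2$.
The circumcenter has barycentric coordinate $o_C=\cos C/(2\sin A\sin A')\ge\cos C/(1+\cos C)$. Undoing the scaling, we have
\begin{equation}
	0.2975\le c_{ij}\le1.45,\qquad o_i\ge0.2156,\qquad 0.2298\le V\le0.4834.
\label{eq:tri}
\end{equation}

\medskip\noindent\textbf{Types $aa'a''g$ and $mm'm''g$.}
The apex is at distance $0.62$ or $0.5$ from the centroid of a horizontal base. By \eqref{eq:tri}, $\mu^2\le1/(9\cdot0.2975)<0.62^2$ for the first base, and $\mu$ is half as large for the second. So both tetrahedra are acute. The coordinate $\lambda_g$ of the power center is respectively
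\[
	\frac{0.7744-1.5V}{0.7688}\in[0.06,0.56]
	\qquad\text{or}\qquad
	\frac{0.37-0.75V}{0.5}\in[0.01,0.40].
\]
Its other coordinates are $o_i-\lambda_g/3>0$.

\medskip\noindent\textbf{Type $b\bar bmm'$.}
Its section at $z=0$ is an acute triangle $pmm'$, with altitude $y/2>0.32$ from $p$. The coordinates of $b$ and $\bar b$ are $\lambda_p/2\pm z/0.64$, so the tetrahedron is acute. Its power center is that of $pmm'$ with weight $0.03-0.32^2=-0.0724$ at $p$. Compared with the circumcenter, the coordinate of $p$ increases, and each other coordinate decreases by at most $0.0362\cdot4\cdot1.45<0.2156$.

\medskip\noindent\textbf{A test for the remaining types.}
In each remaining type, two vertices $u,v$ lie in a vertical plane, which we take as the $xz$-plane. The other two are $E+h_1(k,1,0)$ and $E-h_2(k,1,0)$, where $E$ lies in that plane. Let $n=1+k^2$, and let $h$ stand for either of $h_1,h_2$. Let $\lambda_u,\lambda_v,\lambda_E$ be the barycentric coordinates of the triangle $uvE$, with gradients $G_u,G_v,G_E$. The barycentric coordinates of a point $(X,Y,Z)$ in the tetrahedron are
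\[
	\lambda_u,\quad\lambda_v,\quad\frac{h_2\lambda_E+Y}{h_1+h_2},\quad\frac{h_1\lambda_E-Y}{h_1+h_2},
\]
with each $\lambda$ evaluated at $(X-kY,Z)$. Write $[G,G']=nG^xG'^x+G^zG'^z$. The tetrahedron is acute if
\[
\boxed{\begin{array}{ll}
\text{(i)}&[G_u,G_v]<0,\\[0.5ex]
\text{(ii)}&-h\,[G,G_E]>|kG^x|\quad\text{for }G=G_u,G_v,\\[0.5ex]
\text{(iii)}&h_1h_2\,[G_E,G_E]+|kG_E^x(h_1-h_2)|<1.
\end{array}}
\]
In every case the power center will have the form $(X,-kX,Z)$. It is interior if, at $(nX,Z)$,
\[
\boxed{\ \text{(iv)}\quad\lambda_u>0,\qquad\lambda_v>0,\qquad h\lambda_E>|kX|.\ }
\]

For the three types containing $gg'$, put the edge of $B$ at $(\pm l,0)$, with $a$ and $b$ above $(l,0)$. Then $E=(e,0.5)$ in the $xz$-plane, and the two centroids are $(e+kh_1,h_1)$ and $(e-kh_2,-h_2)$. One of their abscissas has absolute value $|e|+|k|h_j$, which is at most $0.235h_j$ by \eqref{eq:skew}. So $r=0.235-|k|$ is nonnegative, $n\le1.0553$, and $|e|\le r\max h_j$. Also, $e$ lies between the two abscissas. From \eqref{eq:size} and \eqref{eq:skew} we obtain
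\begin{gather*}
	0.442\le h/l\le0.731,\qquad h^2\le0.1334,\qquad 0.0995\le hl\le0.21,\\
	|e|/l\le\min\{0.15,\ 0.731r\},\qquad |e|\,l\le\min\{0.0375,\ 0.21r\}.
\end{gather*}
For either triangle, $V/2$ is $l^2/3$ plus the squared distance from the centroid to the origin. So the points with equal power to $g$ and $g'$ are those of the form $(X,-kX,Z)$, and that power is
\[
	nX^2-2eX+(Z-0.5)^2-l^2/3+0.12 .
\]

\medskip\noindent\textbf{Type $aa'gg'$.}
The gradients are $(\pm0.62,\,l\pm e)/(1.24\,l)$ and $G_E=(0,-1/0.62)$. Conditions (i) and (iii) hold because $l,h<0.62$. Condition (ii) follows from
$h|e|+0.3844|k|\le0.1334r+0.3844|k|\le0.091<hl$.
At the power center, $X=0$ and $1-\lambda_E=(\frac43l^2-0.0056)/0.7688\in[0.29,0.63]$. The coordinates of $a$ and $a'$ are $(1-\lambda_E\mp\lambda_Ee/l)/2>0$, so (iv) holds.

\medskip\noindent\textbf{Type $abgg'$.}
Let $d=l-e$. Then $G_a=(0.18,d)/(0.8d)$, $G_b=(0.62,-d)/(0.8d)$, and $G_E=(-1/d,0)$. Condition (i) holds because $0.1116n<0.118<0.124<d^2$. Condition (ii) holds because $|k|d<0.28\,l<h$. Condition (iii) reads $nh_1h_2<d\,(d-|k||h_1-h_2|)$. The left side is at most $0.57\,l^2$, and each factor on the right is at least $(1-0.731\cdot0.235)\,l>0.82\,l$.

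At the power center, $Z=0.57$ and $Xd/l^2=\frac23-0.0462/l^2\in[0.398,0.54]$. Hence $\lambda_E=(l-nX)/d\le l/d-0.398(l/d)^2<0.63$, so $0.8\lambda_a=0.25-0.18\lambda_E$ and $0.8\lambda_b=0.55-0.62\lambda_E$ are positive. Finally, $nX\le0.671\,l$, so $h(l-nX)>0.145\,l^2>|k|Xd$.

\medskip\noindent\textbf{Type $bmgg'$.}
Let $\Delta=0.5l-0.32e\in[0.452\,l,0.548\,l]$. Then
\[
	G_b=(0.5,-e)/\Delta,\qquad G_m=-(0.18,\,l-e)/\Delta,\qquad G_E=(-0.32,\,l)/\Delta .
\]
Condition (i) holds because $e(l-e)\le0.0375<0.09n$. The two cases of (ii) are
\begin{align*}
	h\,(0.16n+el)&\ge(0.0707-0.093r)\,l>0.274|k|\,l\ge0.5|k|\Delta,\\
	h\,(l(l-e)-0.0576n)&>0.037\,l>0.18|k|\Delta .
\end{align*}
Condition (iii) reads $h_1h_2(0.1024n+l^2)<\Delta\,(\Delta-0.32|k||h_1-h_2|)$. The left side is at most $(0.058+0.134)\,l^2=0.192\,l^2$. Each factor on the right is at least $(0.5-0.234r-0.093|k|)\,l\ge0.445\,l$, and $0.445^2>0.198$.

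The power center satisfies $2lX+0.64Z=l^2+0.0724$ and $2eX+Z=0.37-l^2/3$. Thus $4X\Delta=\frac{91}{75}l^2-0.1644$, which gives
\[
	0.0649\le X\Delta/l^2\le0.19,\qquad 0.118\le X/l\le0.4204,\qquad 0.217\le Z\le0.345 .
\]
We have $\lambda_b\Delta=0.5nX-eZ\ge(0.059-0.052)\,l>0$, and
\[
	\lambda_m\Delta=l(0.5-Z)+e(Z-0.32)-0.18nX\ge(0.155-0.016-0.08)\,l>0 .
\]
Finally, $Z\ge0.249-0.177r$, so $\lambda_E\Delta=lZ-0.32nX\ge(0.107-0.177r)\,l$. Therefore
$h\lambda_E\Delta\ge(0.047-0.079r)\,l^2>0.19|k|\,l^2\ge|k|X\Delta$.

\medskip\noindent\textbf{Type $bgmm'$.}
Now use the vertical plane through $b$ and $g$, with the origin at the midpoint $E$ of $mm'$. Let $2l$ be the side opposite the corner, and let $q=y/6\in[0.1105,0.1826]$ be one sixth of the altitude on that side. Again $|k|\le0.235$, and $h=l/(2\sqrt n)$. With $d=q\sqrt n$, we have $b=(3d,0.32)$ and $g=(-d,0.5)$. With $\Delta=1.82d$,
\[
	G_b=(0.5,d)/\Delta,\qquad G_g=(-0.32,3d)/\Delta,\qquad G_E=-(0.18,4d)/\Delta .
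\]
Condition (i) is $3q^2<0.16$. The two cases of (ii) are
\[
	l\,(0.09/q+4q)>0.49>1.82|k|,\qquad l\,(12q-0.0576/q)>0.33>1.1648|k| .
\]
Condition (iii) is $l^2(0.0324/q^2+16)<4\cdot1.82^2n$, whose left side is less than 7.

The power center satisfies
\[
	6dX+0.64Z=9d^2+0.0724-\tfrac14l^2,\qquad -2dX+Z=-3d^2+0.37-\tfrac7{12}l^2 .
\]
Hence $Z=(1.1824-2l^2)/3.64\in[0.125,0.231]$ and $1.5d^2-dX\in[0.0164,0.0197]$. So $U=nX/d$ lies in $[-0.12,1.1]$. It follows that $1.82\lambda_b=0.5U+Z$ and $1.82\lambda_g=3Z-0.32U$ are positive, and that $\lambda_E=1-(0.18U+4Z)/1.82>0.38$. The last part of (iv) is $l\lambda_E>2|kU|q$, which holds because $0.15>0.095$.
\end{proof}

Because all these inequalities are strict, the slab can be bent and stacked. Let $\Sigma\subset S^3$ be a closed piecewise smooth surface with metric $g_\Sigma$, divided into curvilinear polygons. An \emph{$\eta$-shell} over $\Sigma$ is an embedding $\Phi\colon\Sigma\times[0,1]\to S^3$ with $\Phi(x,0)=x$, smooth over each closed polygon, whose induced metric is within a factor $1+\eta$ of $g_\Sigma+u^2dt^2$. Here $u$ is a positive continuous function on $\Sigma$, smooth on each polygon. Two tetrahedra in $\Real^4$ \emph{match} along a common triangle if they lie on opposite sides of its linear span.

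\begin{lemma}
\label{L:shell}
There is an absolute constant $\eta>0$ with the following property. If the corner angles of $\Sigma$ lie in $[100\dg,144\dg]$, then any $\eta$-shell over $\Sigma$ is approximated by arbitrarily fine complexes of good tetrahedra that match along all interior triangles. The boundary of each complex consists of two triangulations, inscribed in $\Sigma$ and in $\Phi(\Sigma\times\{1\})$, with the tetrahedra on the side of the shell. The first refines the polygons. Both have angles in $(47\dg,78\dg)$, and the ratio of their longest and shortest edges stays bounded.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{L:surface} with $\lambda=\kappa$ and $\e=\eta$ to the metric $g_\Sigma/u^2$. Divide $[0,1]$ into $\lfloor1/(2.24s)\rfloor$ equal intervals, and place the vertices of one slab in each, taking midpoints and centroids in local coordinates on the polygons. Subtract $0.27$ from all the weights, which does not affect power centers, and multiply them by $(su)^2$. Realize a vertex $(x,t)$ of weight $w$ as $\sqrt{1+w}\;\Phi(x,t)\in\Real^4$. The vertices of type $a$ then lie on $S^3$.

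Each tetrahedron is determined by one triangle or two adjacent triangles, which we can unfold into the plane. After scaling by $1/(su)$, its edge lengths and weights are within $O(\eta)+o(1)$ of those of a tetrahedron in Lemma~\ref{L:slab}, and it has the same orientation. Those tetrahedra form a compact family. So for small $\eta$ and $s$, our tetrahedra match and are centered, with $\mu=O(s)$ and $|f|=1+o(1)$. By \eqref{eq:good}, they are good.
\end{proof}


\section{Advancing a Front in the Sphere}
\label{S:front}

A shell can only be built on a nearly smooth surface with suitable corner angles, and the boundary of a normal cone is far from smooth. In this section we improve such a boundary by covering it with layers of joins.

A \emph{front} is an embedded two-sphere $\Sigma\subset S^3$ with a chosen side, its \emph{room}, and a division into curvilinear polygons, its \emph{faces}, three at each vertex. Each face lies in a hyperplane $\ip{x,v}=c$ with $c\ge0$, and so on a round sphere. Near any point of $\Sigma$, the room is defined by the inequalities $\ip{x,v}\le c$ of the incident faces. We require the three inward normals at each vertex to span an acute spherical triangle. The \emph{bend} of an edge is the angle between the normals of its two faces. The bends are sides of these spherical triangles, and the corner angles of the faces are supplements of their angles. Thus every bend is acute and every corner is obtuse.

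A \emph{lining} of $\Sigma$ is a complex of centered simplices obtained from a fine triangulation that refines its faces, by moving each vertex slightly within the hyperplanes that contain it and then straightening. We require each simplex to keep its orientation in its face or edge, as seen from the center of the corresponding sphere or circle. The lining is \emph{inscribed} if no vertex moves. We also allow $\Sigma$ to be a smooth sphere, in which case a lining is a fine inscribed triangulation with consistently oriented acute triangles. A lining is \emph{$L$-tame} if all its simplices satisfy
\begin{equation}
	\boxed{\ \mu(\sigma)\le L/4\qquad\text{and}\qquad|f_\sigma|^2\ge1-L^2/4.\ }
\label{eq:tame}
\end{equation}

Given a lining $K$ and a small $L>0$, remove from the room every point whose power with respect to some vertex of $K$ is less than $L^2$. What remains is defined by the inequalities $\ip{x,v}\le c=1-L^2/2$. Let $\Sigma'$ be its boundary. For $\sigma\in K$, let $F_\sigma$ be the part of $\Sigma'$ where equality holds for all vertices of $\sigma$. We say that $K$ \emph{advances by $L$} if the following hold.
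\begin{itemize}
\item $K$ is $L$-tame.
\item The sets $F_\sigma$ are cells of dimension $2-\dim\sigma$ that form a decomposition of $\Sigma'$ dual to $K$.
\item For each triangle $T$, the point $F_T$ lies on the room side of the span of $T$.
\end{itemize}
In this case $\Sigma'$ is again a front. Indeed, $T*F_T$ is good by Lemma~\ref{L:level}, and the angles of the triangle of normals at $F_T$ are dihedral angles of $0*T*F_T$.

\begin{lemma}
\label{L:layer}
Suppose $K$ advances by $L<1/2$, and let $K'$ be a sufficiently fine $L$-tame lining of $\Sigma'$. The tetrahedra $\sigma*\rho$, where $\sigma\in K$ and $\rho$ is a maximal simplex of $K'$ in $F_\sigma$, are good. They match in pairs along all triangles except those of $K$ and $K'$. Each triangle of $K$ has one tetrahedron, on the room side, and each triangle of $K'$ has one, on the side away from the new room.
\end{lemma}

\begin{proof}
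By \eqref{eq:tame}, Lemma~\ref{L:level} applies with $D^2\ge L^2/2$. It gives $\mu^2\le L^2<c<|f|^2$, so the tetrahedra are good.

Duality pairs up the interior triangles in two ways. If $\rho$ and $\rho'$ are adjacent within $F_\sigma$, project orthogonally along the span of $\sigma$. This moves the center of the sphere containing $F_\sigma$ to the origin, so $\sigma*\rho$ and $\sigma*\rho'$ match by the orientation condition. Otherwise, the two tetrahedra are $\sigma*\rho_0*y$ and $\sigma*\rho_0*v$, where $\rho_0*y$ belongs to $F_\sigma$ and $\rho_0$ belongs to its boundary cell $F_{\sigma*v}$. Project along both the span of $\sigma$ and the direction of $\rho_0$. We obtain points $\bar\rho_0,\bar y,\bar v$ in a plane, with $\ip{\bar y-\bar\rho_0,\bar v}<0$. Because $\rho_0*y$ is centered, $\bar y-\bar\rho_0$ becomes perpendicular to $\bar\rho_0$ as $K'$ gets finer. Because the faces of $\Sigma'$ meet transversally, $\bar v$ stays away from the line spanned by $\bar\rho_0$. So that line separates $\bar y$ from $\bar v$.

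The claim about $K$ is part of the definition of advancing. For a triangle $\rho$ in $F_v$, the room side of its span is the side toward which $\ip{\cdot,v}$ decreases, so $v$ is on the other side.
\end{proof}

We call this complex a \emph{layer}. We need two kinds of layers. The first reduces the bends of any front.

\begin{lemma}
\label{L:bevel}
Suppose every bend of a front is less than $\tau\le90\dg$. For all sufficiently small $L$, the front has a lining with edges of length $O(L)$ that advances by $L$, and every bend of the new front is less than $3\tau/4$.
\end{lemma}

\begin{proof}
Measure lengths in units of $L$, and weights and powers in units of $L^2$. As $L\to0$, the room converges locally to a half-space, a dihedral wedge, or a trihedral cone in $\Real^3$, from a finite list. Let $b=\tan(\tau/2)$. We choose $\delta$ small, then $\e$ much smaller, then $L$, and finally the fineness of the core meshes below. The numerical values in the proof are limits under these choices, and the strict inequalities we derive from them persist.

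\emph{The lining.} Put a vertex of weight $2b^2$ at each vertex of the front. Along each edge, put vertices of weight $b^2+\delta^2$, starting at distance $b+\delta$ from each end and equally spaced at distance $2\delta+o(1)$. Call all these vertices \emph{beads}. They acquire their weights by negligible displacements within their hyperplanes. The segment between consecutive beads is centered, with $\mu^2=O(\delta)$, and the power at its power center is $-b^2$. For the first segment on an edge, that center is at distance $b$ from the vertex of the front.

The \emph{core} of a face $F$ is the set of its points with power at least $\e$ with respect to all the beads on $\partial F$. It is a polygon with one circular arc for each bead. Consecutive arcs meet at distance $b$ from the edge, opposite the power center of their two beads. The arc of a corner bead has radius $\sqrt2\,b$ and ends $45\dg$ from each edge; it has positive length because the corner is obtuse. Near a corner, the core stays at distance at least $b$ from the lines of both edges. If the arcs of beads $v,v'$ meet at $z$, then the triangle $vv'z$ is acute, so the core has an obtuse angle at $z$.

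Triangulate the core by Lemma~\ref{L:surface} with $\lambda=4/3$, using vertices of weight zero. Join each boundary segment to the bead of its arc, and add the triangles $vv'z$. These triangles fill the collar between the core and $\partial F$. Lemma~\ref{L:level}, with $c=1-\e L^2/2$ in the original units, shows that all these joins are centered, with $\mu^2\le\e$. Their power centers are within $O(\e)$ of the core. So we have an $L$-tame lining $K$. Let $K_F$ be its part in $F$.

\emph{The new front.} Say that a vertex of $K$ \emph{owns} a point of the room if it minimizes the power there. The surface $\Sigma'$ consists of the points whose minimum power is $1$. Which vertex of $K_F$ has least power at $x$ depends only on the normal projection of $x$ to the sphere of $F$. In this power diagram, the cell of a core vertex lies within $O(\e)$ of the core: it is convex and contains its vertex, and some bead has negative power at every point of $F$ farther from the core. Let the \emph{zone} of $F$ consist of the points at height at most $1+O(\e)$ over this neighborhood of the core. A core vertex owns no point of power at most 1 outside its zone.

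We make three observations. In the last two, the vertex of the front is the origin, $e$ and $e'$ are the unit vectors along the edges of $F$, and $e''$ is the unit vector along the third edge. Comparison with the corner bead shows that a bead interior to the edge $e$ can own $x$ only if $\ip{x,e}\ge b$.
\begin{enumerate}
\item \emph{Different zones are disjoint.} Seen from an edge of $F$, the zone of $F$ lies within the angle $\arctan(1/b)=90\dg-\tau/2$ of $F$. This is less than half the dihedral angle.

\item \emph{No bead interior to $e''$ owns a point $x$ in the zone of $F$.} Let $\theta<\tau$ be the angle between $e''$ and the plane of $F$. The projection of $-e''$ to that plane has length $\cos\theta$ and makes acute angles with $e$ and $e'$. It is therefore a positive combination of the inward unit normals of these edges in $F$, with coefficients summing to at least $\cos\theta$. Hence $\ip{x,e''}\le\sin\theta-b\cos\theta<b$.

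\item \emph{Beads interior to $e$ and to $e'$ never own the same point.} Such a point would satisfy $\ip{x,e}\ge b$ and $\ip{x,e'}\ge b$. Since the corner is obtuse, it would project into the interior of the core, where some core vertex has smaller power.
\end{enumerate}
By the first two observations, only $K_F$ matters in the zone of $F$. Each triangle of $K_F$ contains its power center, so each interior edge is strictly locally regular. By the Delaunay lemma for weighted points~\cite{ES}, applied in convex neighborhoods, the power diagram near the core is dual to $K_F$. Within the zone, $\Sigma'$ is a graph over this diagram, at height about 1.

Outside the zones, only beads own points of $\Sigma'$. By the third observation, the only ties there are between consecutive beads. Each such pair contributes one arc of a circle of radius $\sqrt{1+b^2}$ around its edge, running from one zone to the other. So $\Sigma'$ has exactly one vertex for each triangle of $K$ and one arc for each edge. Each $F_v$ is a region on a sphere bounded by a single cycle, and hence a disk. Thus $K$ advances.

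\emph{The new bends.} They are the angles subtended at the points $F_T$ by the edges of the triangles $T$. For core triangles they tend to zero. For a collar triangle, $F_T$ is at height 1 above a core vertex $z$ of $T$, and the beads of $T$ are at distance $b$ or $\sqrt2\,b$ from $z$. Two beads of $T$ subtend at most $\arctan(b/\sqrt{1+b^2})$. So the largest bend is
\[
	\arctan\bigl(\sqrt2\tan(\tau/2)\bigr)\le\tau/\sqrt2<3\tau/4. \qedhere
\]
\end{proof}

The second kind of layer applies once the bends are small, and it controls the corner angles.

\begin{lemma}
\label{L:voronoi}
For all $\gamma>0$ and $\Lambda\ge1$, there are constants $A$ and $\tau>0$ with the following property. Let $\Sigma$ be a smooth sphere or a front with bends less than $\tau$. For all sufficiently small $s$, every inscribed lining with edge lengths in $[s,\Lambda s]$ and angles at most $84\dg$ advances by $As$. The new front has bends less than $\gamma$, and each of its corner angles is within $\gamma$ of the supplement of an angle of the lining. If $\Sigma$ is smooth, the new front is a graph over $\Sigma$ with height $O(As)$ and slope less than $\gamma$.
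\end{lemma}

\begin{proof}
Scale by $1/s$. First suppose the lining is a triangulation of a plane in $\Real^3$, with angles at most $85\dg$. It is the Delaunay triangulation of its vertices. The balls of radius $A$ around the vertices are bounded above by the graph of $\sqrt{A^2-d^2}$, where $d\le\Lambda$ is the distance to the nearest vertex. This graph has slope $O(\Lambda/A)$, and its cells project to the Voronoi cells, whose angles are the supplements of the Delaunay angles. Since $\mu$ and the circumradii are $O(\Lambda)$, all the claims hold for large $A$. The angle bound keeps each circumcircle a definite distance from all the other vertices, so the claims are uniformly stable under small perturbations.

In general, project the part of the lining within distance $10A$ of any point to the tangent plane of a nearby face. This moves it by $O(A\tau)+o(1)$ and gives a flat configuration of the kind just considered. Choose $\tau$, and then $s$, small enough.
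\end{proof}


\section{Arbitrary Normal Fans}
\label{S:main}

We can now solve the refinement problem.

\begin{theorem}
\label{Th:refine}
For every acute star $P$ in $\Real^4$, there is an acute star $P'$ such that the cones over the faces of $P'$ refine the normal fan of $P$.
\end{theorem}

\begin{proof}
The normal fan divides $S^3$ into convex cells $N(v)\cap S^3$, one for each vertex $v$ of $P$. At the vertex of this cell dual to a facet $vv_1v_2v_3$, the inward normals are $v-v_1$, $v-v_2$, and $v-v_3$. They span an acute spherical triangle, because the facet is acute. So the boundary of each cell is a front. Choose a small round ball inside each cell. We fill the cell from the outside in, keeping all layers thin enough to miss the ball. Each lining is chosen fine enough that Lemma~\ref{L:layer} fills the layer behind it.

\emph{Reducing the bends.} Apply Lemma~\ref{L:bevel} with $\tau=90\dg$ to all cells at once. Use the same parameters everywhere, one set of beads for each edge, and one core mesh for each face. Neighboring cells then have the same lining on their common face, and the cones over that lining subdivide the corresponding cone of the normal fan. From now on the cells are independent. Repeating Lemma~\ref{L:bevel} makes the bends as small as we like.

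\emph{Improving the corners.} Mesh the front using the first row of \eqref{eq:table}, and advance by Lemma~\ref{L:voronoi}. The corner angles now lie in $[96\dg,137\dg]$. Mesh the new front using the second row, and advance again. The corner angles now lie in $[100\dg,144\dg]$. In both steps we can take $\Lambda=2$, so the constants in Lemma~\ref{L:voronoi} do not depend on the front. We choose these constants in reverse order, before deciding how often to apply Lemma~\ref{L:bevel}. In this way the resulting front $\Sigma$ has bends less than any prescribed $\gamma$.

\emph{Reaching a smooth sphere.} Choose a smooth unit vector field $\nu$ near $\Sigma$ within $O(\gamma)$ of the inward normals of all incident faces. The time $T$ needed to flow from $\Sigma$ is a Lipschitz function, and in a small neighborhood of $\Sigma$ its gradient is within $O(\gamma)$ of $\nu$. Fix a small $\delta>0$, and mollify $T$ at a scale much smaller than $\delta$. The gradient bound persists, so the level set of the mollified function at $\delta$ is a smooth sphere $\Sigma_0$. In flow coordinates, it is a graph over $\Sigma$ with height $(1+O(\gamma))\delta$ and slope $O(\gamma)$. If $\gamma$ is a small enough absolute constant, the region between $\Sigma$ and $\Sigma_0$ is therefore an $\eta$-shell, with $u=\delta$. Fill it by Lemma~\ref{L:shell}.

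\emph{Crossing the cell.} A smooth two-sphere in $S^3$ bounds a smooth ball on each side~\cite{A}, and removing a round ball from the interior of a smooth ball leaves a region diffeomorphic to $S^2\times[0,1]$~\cite{P}. So $\Sigma_0$ and the boundary of our small ball are the extreme level sets of a smooth function without critical points on the region between them. Its gradient lines are orthogonal to its level sets. We can therefore choose level sets $\Sigma_0,\Sigma_1,\dots,\Sigma_N$, ending at the ball, so close together that the gradient flow makes each region between consecutive ones an $\eta/2$-shell.

Suppose the last shell filled ends at $\Sigma_j$, with $j<N$. Lemma~\ref{L:shell} supplies arbitrarily fine inscribed linings of $\Sigma_j$, with angles in $(47\dg,78\dg)$ and bounded ratio of edge lengths. Advance by Lemma~\ref{L:voronoi}. The new front has corner angles in $[100\dg,144\dg]$, and it is a graph over $\Sigma_j$ whose height and slope are as small as we like. The same gradient lines, with their parameter rescaled affinely, thus make the region between this front and $\Sigma_{j+1}$ an $\eta$-shell. Fill it by Lemma~\ref{L:shell}, and continue.

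Finally, join the lining of $\Sigma_N$ to the center $v\in S^3$ of the ball. This sphere lies in a hyperplane $\ip{x,v}=c$ with $c$ close to 1, so the new tetrahedra are good by Lemma~\ref{L:level}.

\emph{The result is a fan.} We have built finitely many good tetrahedra, which match in pairs along all their triangles. Hence every generic ray from the origin meets the same number of them. A generic ray near the center of one of the small balls meets exactly one. A finite family of full-dimensional simplicial cones that match in pairs along their facets and cover a generic point once is a complete fan \cite[Section~4.5]{DRS}. Every three-dimensional cone of the normal fan is a union of cones over triangles of the first lining, so our fan refines the normal fan.
\end{proof}

\begin{theorem}
\label{Th:main}
Every acute star in $\Real^4$ extends to an acute triangulation of $\Real^4$. Consequently, $\Real^d$ has an acute triangulation if and only if $d\le4$.
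\end{theorem}

\begin{proof}
Let $P_0$ be the given acute star. Given $P_j$, take $P'$ from Theorem~\ref{Th:refine} and set $P_{j+1}=RP'$. Choose $R$ so large that Lemma~\ref{L:nest} applies and $P_{j+1}$ contains the ball of radius $j+1$. Then $P_{j+1}$ is again an acute star. The triangulations of $P_0$ and of the regions between consecutive polytopes agree on their common boundaries. Their union is an acute triangulation of $\Real^4$, and it is locally finite because each $P_j$ contains finitely many simplices.

The 600-cell provides a first acute star. The cases $d\le2$ are trivial, the case $d=3$ is in \cite{ESU}, and nonexistence for $d\ge5$ is in \cite{Krizek,KPP}.
\end{proof}


\section{Further Research}
\label{S:outro}

Our construction decides existence, but we have made no attempt to estimate its size. The inequality of Kopczy\'nski \emph{et al.}~\cite{KPP} forces the number of vertices to grow at least exponentially with the number of shells. How slowly can the dihedral angles of an acute triangulation of $\Real^4$ approach $90\dg$, as a function of the distance from the origin? Can the vertex degrees be bounded?

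The simplices of Lemma~\ref{L:nest} become arbitrarily long, whereas numerical methods need small elements. Does $\Real^4$ have an acute triangulation whose simplices have bounded diameter?

Finally, bounded four-dimensional domains remain poorly understood. The four-dimensional cube has no acute triangulation~\cite{KPP}, while our polytopes $P_j$ have acute triangulations with arbitrarily many layers of interior vertices. Which convex 4-polytopes have an acute triangulation?


\end{document}
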